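# Archimedean zeta integrals of affine spherical varieties

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $G$ be a split connected reductive group over $\mathbb Q$, $H$ a split connected reductive subgroup, and $B$ a Borel subgroup such that $BH$ is open in $G$. Assume that $B\cap H$ is connected. The affine spherical variety $X=G/H$ has a zeta integral over each of the fields $F=\mathbb Q_p,\mathbb R,\mathbb C$, defined as follows.

Let $\Lambda$ be the lattice of characters of $B$ trivial on $B\cap H$. For $\chi\in\Lambda$ put $f_\chi(bh)=\chi(b)^{-1}$. Let $C\subset\Lambda_{\mathbb R}$ be the cone spanned by those $\chi$ for which $f_\chi$ is regular on $G$, and $C^\circ$ its interior. Let $K_F\subset G(F)$ be the maximal compact subgroup attached to a Chevalley basis. For archimedean $F$, choose $g_F\in G(F)$ so that the Cartan involution of $g_F^{-1}K_Fg_F$ preserves $H(F)$. For $F=\mathbb Q_p$ put $g_F=1$. With the probability measure on $K_F$ and the normalized absolute value of $F$, set

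$$Z_F(s)=\int_{K_F}|f_s(kg_F)|\,dk,\qquad s\in\Lambda_{\mathbb C},\ \operatorname{Re}s\in C. \tag{1}$$

This is the open-orbit $H$-period of the spherical vector in an unramified principal series. It continues meromorphically to $\Lambda_{\mathbb C}$ by resolution of singularities.

At finite places the evaluation of (1) is the unramified computation which attaches an $L$-function to $X$ ([17], [18]). To write global period formulas with completed $L$-functions, one needs the same computation at infinity. There it has been done only for special families. The difficulty is that the functional equations determine $Z_F$ only up to a Weyl-invariant function, and $Z_F$ is no longer rational in any variable. We solve the problem uniformly. Put

$$\zeta_{\mathbb Q_p}(a)=(1-p^{-a})^{-1},\qquad \zeta_{\mathbb R}(a)=\pi^{-a/2}\Gamma(a/2),\qquad \zeta_{\mathbb C}(a)=2(2\pi)^{-a}\Gamma(a).$$

Let $\mathcal A$ be the set of nonconstant affine functions $\ell:\Lambda\to\mathbb Z$, and $\mathcal A^+$ the subset of those whose linear part $\bar\ell$ is positive on $C^\circ$.

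THEOREM I. *There is a unique finitely supported function $m:\mathcal A^+\to\mathbb Z$, with $\ell(0)>0$ on its support, such that*

$$Z_F(s)=e^{\langle s,y_F\rangle}\prod_{\ell}\left(\frac{\zeta_F(\ell(s))}{\zeta_F(\ell(0))}\right)^{m(\ell)}$$

*for $F=\mathbb R$, for $F=\mathbb C$, and for $F=\mathbb Q_p$ with $p$ large. Here $y_F\in\Lambda_{\mathbb R}^*$, and $y_F=0$ in the last case.*

Thus each Euler factor of the $p$-adic answer is replaced by the corresponding Gamma factor. The exponential reflects the choice of base point. No classification of spherical varieties is used.

We also obtain the archimedean Ichino–Ikeda integrals, with their constants. Let $\varphi_\lambda$ be the spherical function of $G(F)$ for $g_F^{-1}K_Fg_F$, parametrized so that it is tempered for imaginary $\lambda$. Put $\Delta_G=\prod_i\zeta_F(e_i)$, where the $e_i$ are the degrees of the basic invariant polynomials on $\operatorname{Lie}G$, and

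$$L_F(1,\lambda,\mathrm{Ad})=\zeta_F(1)^{\operatorname{rk}G}\prod_{\text{roots }\alpha}\zeta_F(1+\langle\lambda,\alpha^\vee\rangle).$$

THEOREM II. *Suppose that $B\cap H=1$ and that $X$ is strongly tempered, that is, $\varphi_0$ is integrable over $H(\mathbb R)$. There are a Weyl-invariant multiset $\Theta$ of coweights and an invariant volume form $\omega$ on $H$, defined over $\mathbb Q$, with the following property. For every $F$ as in Theorem I, with $dh=\Delta_H|\omega|$,*

$$\int_{H(F)}\varphi_\lambda(h)\,dh=\frac{\Delta_G}{\Delta_H}\cdot\frac{\prod_{\theta\in\Theta}\zeta_F(\frac12+\langle\lambda,\theta\rangle)}{L_F(1,\lambda,\mathrm{Ad})}.$$

*The integral converges absolutely when $|\operatorname{Re}\langle\lambda,\theta\rangle|<\frac12$ for all $\theta\in\Theta$.*

Here $|\omega|$ is formed with the standard self-dual measure on $F$. Theorem II covers $SO_{n+1}\times SO_n$ for all $n$.

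*Remark.* 0. Non-split forms and Whittaker-induced models are not treated. For the Whittaker model of $PGL_2(\mathbb R)$ the analogue of (1) is already a Bessel function rather than a Gamma product.

1. The $p$-adic theory is due to Casselman–Shalika [5], Kato–Murase–Sugano [11], Ichino–Ikeda [8], Wan–Zhang [20] and, in general, Sakellaridis [17]. The product formula of [17] rests on combinatorial statements which are checked in examples. Where these computations apply, they identify $m$ and $\Theta$.

2. The archimedean precedents are the $c$-functions of symmetric spaces ([6], [16]), Stade's integral for $GL_{n+1}\times GL_n$ [19], the Whittaker integrals of Ishii–Stade for $SO_{2n+1}\times GL_m$ [10], and the triple product integral ([1], [21]). I know of no earlier result for general $X$.

3. The reduction to $SL_2$ along Knop's action is the method of [17]. Lemma 2 refines Brion's description [3] of generators of the little Weyl group. The factorization of the integral in Theorem II is taken from the $p$-adic case ([18], [20]). The step which replaces rationality at infinity is to match the asymptotics of $Z_F$ in two opposite half-planes. It uses the convexity of Kempf–Ness [12] and Igusa's method of estimating zeta integrals [9].

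*Structure of the paper.* Section 2 collects the geometry of $H$-orbits on the flag manifold. Section 3 derives functional equations which are uniform in $F$. Both theorems are proved in Section 4. Section 5 gives examples, and Section 6 a branching formula for spherical functions of orthogonal groups.

## 2. Spherical varieties

We use four standard facts.

(a) ([4]; [14, §2].) The cone $C$ spans $\Lambda_{\mathbb R}$. An element $\chi\in\Lambda$ lies in $C^\circ$ exactly when $f_\chi$ is regular with zero set $G\setminus BH$. The parabolic subgroup $P$ attached to such a dominant weight is the stabilizer of $BH$. It has a Levi decomposition $P=LU$ over $\mathbb Q$ such that $S=P\cap H$ lies between $[L,L]$ and $L$.

Choose the split maximal torus $T$ in $L\cap B$. Changing the Chevalley basis accordingly multiplies $Z_F$ by an exponential, which is trivial for large $p$. The roots orthogonal to $\Lambda$ are those of $L$, so the pointwise stabilizer of $\Lambda$ in the Weyl group $W$ is $W_L$. Our hypothesis says that $S$ is connected, or equivalently that $\Lambda$ is saturated in $X^*(T)$.

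Let $\mathcal B=B\backslash G$, and let $\mathcal L_\chi$ be the line bundle whose sections satisfy $f(bg)=\chi(b)^{-1}f(g)$. The *rank* of an $H$-orbit $Y\subset\mathcal B$ is the rank of the lattice of $\chi$ for which $\mathcal L_\chi|_Y$ has a nonzero invariant section. The open orbit $Y_0$ has maximal rank. For a simple root $\alpha$, let $\pi_\alpha:\mathcal B\to P_\alpha\backslash G$ be the $\mathbb P^1$-fibration.

(b) ([15].) The set $\pi_\alpha^{-1}\pi_\alpha(Y)$ is one of the following: a single orbit (type G); an open orbit and a section (type U); an open orbit and two disjoint sections (type T); an open orbit and a bisection (type N). In types T and N the stabilizer of a fibre acts on it through a torus and the normalizer of a torus, respectively. The two orbits have equal rank in type U, while the closed orbits have smaller rank in types T and N. The group $W$ acts on the orbits of maximal rank: $s_\alpha$ exchanges the two orbits in type U, and fixes $Y$ otherwise. The stabilizer of $Y_0$ is $W_X\ltimes W_L$, where $W_X$ preserves the positive roots of $L$.

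(c) ([2], [14].) The group $W_X$ acts on $\Lambda_{\mathbb R}$ as a reflection group. Its simple reflections $r_\gamma$ are indexed by the spherical roots $\gamma\in\Sigma$, which are linearly independent nonnegative combinations of simple roots. If $x\in X_*(T)$ is positive on $\Sigma$, then $\operatorname{Ad}(x(t))\mathfrak h\to\mathfrak s\oplus\mathfrak u^-$ as $t\to0$.

(d) ([13], [14].) Put $\xi_\chi=d\log f_\chi(1)\in\mathfrak h^\perp$. Pullback along the linear map $\chi\mapsto\xi_\chi$ identifies $\mathbb C[\mathfrak h^\perp]^H$ with $\mathbb C[\Lambda_{\mathbb C}]^{W_X}$.

Write the half sum of positive roots as $\rho=\rho_L+\rho_P$. Since $\mathfrak g/\mathfrak p=\mathfrak h/\mathfrak s$ with $H$ and $S$ reductive, $2\rho_P\in\Lambda$. The affine action of $W_X$,

$$u\cdot s=u(s+\rho)-\rho=u(s+\rho_P)-\rho_P,$$

therefore preserves the saturated lattice $\Lambda$.

LEMMA 1. (i) *Every $H$-orbit on $\mathcal B$ is defined over $\mathbb Q$.* (ii) *For $\chi\in\Lambda\cap C^\circ$ there is $u\in W_X$ with $-u\chi\in C^\circ$.*

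*Proof.* (i) Each orbit has only even equivariant étale cohomology. Hence the classes of the orbit closures in $H^*_H(\mathcal B)$ are linearly independent. As $G$ and $H$ are split, this ring is generated by Chern classes of bundles defined over $\mathbb Q$. The Galois group therefore fixes the class of each orbit closure, and so fixes each orbit.

(ii) Let $K\subset G(\mathbb C)$ be a compact form whose conjugation $\tau$ preserves $H(\mathbb C)$. Choose $k_0\in K$ with $k_0Bk_0^{-1}=\tau(B)$. The function $g\mapsto\overline{f_\chi(\tau(k_0g))}$ is a regular $B$-eigenfunction on $X$ which is nonzero only on the open orbit. So it is a multiple of $f_{\chi'}$ with $\chi'\in C^\circ$.

Let $k$ be a maximum of $|f_\chi|$ on $K$. The left-trivialized covector $d\log f_\chi(k)$ is imaginary on $\operatorname{Lie}K$, and hence equals $-d\log f_{\chi'}(k_0^{-1}k)$. Thus $\xi_\chi$ and $\xi_{-\chi'}$ are $H$-conjugate. Now apply (d). □

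Call $w\in W$ a *descent* if it has a reduced word $s_k\cdots s_1$ such that each $s_i$ takes $s_{i-1}\cdots s_1Y_0$ to the smaller orbit of a pair of type U.

LEMMA 2. *For each $\gamma\in\Sigma$ one of the following holds.*

(A) *There are a positive root $\delta\in\Lambda$ with $r_\gamma=s_\delta$ and a descent $w$ such that $\alpha=w\delta$ is simple and $wY_0$ is the open orbit of type T for $\alpha$.*

(B) *There is a descent $w$ such that $w'=wr_\gamma^{-1}$ is also a descent.*

*Proof.* Let $x$ be a regular cocharacter, positive on $\Sigma$ and on the simple roots of $L$. We claim that the element $w$ for which $wx$ is dominant is a descent.

Filter $\mathfrak g$ by the spaces $\mathfrak g_{\ge j}$ of $x$-weight at least $j$. The limit in (c) is the associated graded space of $\mathfrak h$. The stabilizer of the point $Bw$ has Lie algebra $\mathfrak h\cap\mathfrak g_{\ge0}$, and its associated graded space is

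$$(\mathfrak s\cap\mathfrak b)\oplus(\mathfrak u^-\cap\mathfrak g_{>0}).$$

So the orbit of $Bw$ has maximal rank, and its codimension is the length $k$ of $w$. Consecutive points $Bs_i\cdots s_1$ lie in a common fibre of some $\pi_\alpha$. The codimension of their orbits must then rise by one at each of the $k$ steps. The rank cannot rise, so it is constant, and every step has type U. This proves the claim.

The spherical roots and the simple roots of $L$ are together linearly independent. Choose $x_0$ generic in the hyperplane $\gamma=0$, subject to being positive on all the others.

Suppose that $\gamma$ is a multiple of a positive root $\delta$. Then $\delta\in\Lambda$ by saturation. Also $s_\delta=r_\gamma$, since they agree on $\Lambda$ and both preserve the positive roots of $L$. Move $x_0$ slightly to the side $\gamma>0$. The claim gives a descent $w$ with $\alpha=w\delta$ simple, and $s_\alpha$ fixes $wY_0$. On this orbit $\mathcal L_\alpha$, the relative tangent bundle of $\pi_\alpha$, has a nonzero invariant section, because $\alpha\in w\Lambda$. This excludes types G and N, and (A) follows.

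Otherwise $x_0$ is regular. The point $r_\gamma x_0$ satisfies the same equality and inequalities as $x_0$. Applying the claim to small perturbations of these two points gives (B). □

## 3. Functional equations

For $n\in\mathbb Z[\mathcal A]$ put $\zeta^n=\prod\zeta_F(\ell)^{n(\ell)}$ and $\bar n=\sum n(\ell)\bar\ell$. The affine action makes $\mathbb Z[\mathcal A]$ a $W_X$-module. We write $\doteq$ for equality up to the exponential of a real affine function of $s$, this factor being $1$ when $F=\mathbb Q_p$ and $p$ is large. The *tube* over a subset of $\Lambda_{\mathbb R}$ is the set of $s$ with real part in it. For a root $\delta$ put $\lambda_\delta(s)=\langle\rho+s,\delta^\vee\rangle$.

Give $\mathcal L_\chi$ the norm $\|f\|(Bkg_F)=|f(kg_F)|$, for $k\in K_F$. Each fibre of $\pi_\alpha$ is then $\mathbb P^1(F)$ with its standard metrics. If $\sigma$ is a section of $\Omega^{\rm top}_Y\otimes\mathcal L_\chi$, then $\|\sigma\|$ is a measure on $Y(F)$. Let $\sigma_1$ be a $G$-invariant section of $\Omega^{\rm top}_{\mathcal B}\otimes\mathcal L_{2\rho}$ over $\mathbb Q$, and $V_F$ the total mass of $\|\sigma_1\|$. Then $V_FZ_F(s)=\int\|\sigma_1\|\,\|f_s\|$.

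Consider a pair of type U. An invariant section of $\Omega^{\rm top}\otimes\mathcal L_{\rho+\mu}$ on the open orbit vanishes to order $a-1$ along the closed orbit, where $a=\langle\mu,\alpha^\vee\rangle$. Its leading coefficient is an invariant section of $\Omega^{\rm top}\otimes\mathcal L_{\rho+s_\alpha\mu}$ on the closed orbit. Similarly, an invariant section of $\mathcal L_\chi$ has leading coefficient in $\mathcal L_{s_\alpha\chi}$. For a linear form $x_1$ of norm one,

$$\int_{\mathbb P^1(F)}\|x_1\|^{a-1}=\frac{\zeta_F(a)}{\zeta_F(a+1)}\qquad(\operatorname{Re}a>0), \tag{2}$$

and the integral diverges for real $a\le0$.

Taking leading coefficients along a descent $w$, we obtain invariant sections $\sigma_w$ of $\Omega^{\rm top}\otimes\mathcal L_{\rho+w\rho}$ and $f^w_\chi$ of $\mathcal L_{w\chi}$ on $wY_0$. They are defined over $\mathbb Q$. Put

$$Z_w(s)=V_F^{-1}\int_{(wY_0)(F)}\|\sigma_w\|\,\|f_s^w\|,\qquad d_w=\sum_{\delta>0,\ w\delta<0}\bigl([\lambda_\delta]-[1+\lambda_\delta]\bigr).$$

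For the descents constructed in Lemma 2 no root of $L$ occurs in this sum, so $d_w\in\mathbb Z[\mathcal A^+]$. By (2) and Fubini's theorem, $Z_w$ converges absolutely on the tube over $C$, and

$$Z_F=\zeta^{d_w}Z_w. \tag{3}$$

LEMMA 3. *Let $x_1,x_2$ be linear forms on $F^2$ with determinant $1$. Then*

$$R(a,b)=\frac{\zeta_F(a+b)}{\zeta_F(a)\zeta_F(b)}\int_{\mathbb P^1(F)}\|x_1\|^{a-1}\|x_2\|^{b-1}$$

*is entire, grows at most exponentially in vertical strips, and satisfies $R(a,b)=R(1-b,1-a)$.*

*Proof.* Let $\Phi$ be the standard Gaussian on $F^2$, or the characteristic function of $\mathbb Z_p^2$. By polar coordinates, $R(a,b)$ is a constant times the pairing of $\Phi$ with

$$\frac{|x_1|^{a-1}}{\zeta_F(a)}\cdot\frac{|x_2|^{b-1}}{\zeta_F(b)}.$$

This is an entire family of tempered distributions with the stated growth. By Tate's local functional equation, the symplectic Fourier transform replaces $(a,b)$ by $(1-b,1-a)$. It also fixes $\Phi$. □

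Let $\mathcal G\subset\mathbb Z[\mathcal A]$ be spanned by the elements $[\ell]-[1-\ell]$. Let $\nu=\sum[1+\lambda_\delta]$, summed over the roots of $U$.

PROPOSITION. *For $r=r_\gamma$ there are $n_\gamma,n'_\gamma\in\mathbb Z[\mathcal A^+]$, independent of $F$, such that:*

1. *$Z_F/\zeta^{n_\gamma}$ is holomorphic on the tube over the interior of the convex hull of $C\cup r\cdot C$, and $(Z_F/\zeta^{n_\gamma})(s)\doteq(Z_F/\zeta^{n'_\gamma})(r\cdot s)$;*
2. *$\bar n_\gamma=\bar n'_\gamma=0$;*
3. *$(n_\gamma+\nu)-r(n_\gamma'+\nu)\in\mathcal G$.*

*Proof.* Modulo $\mathcal G$ we have $[\lambda_\delta]\equiv[1+\lambda_{-\delta}]$. Hence $d_w+\nu\equiv\nu_w$, where $\nu_w=\sum[1+\lambda_\delta]$ is summed over the roots $\delta$ outside $L$ with $w\delta>0$.

*Case* (B). Take $n_\gamma=d_w$ and $n'_\gamma=d_{w'}$. For $s\in\Lambda$, the sections $\sigma_wf^w_s$ and $\sigma_{w'}f^{w'}_{r\cdot s}$ are invariant sections of the same bundle on the same orbit. Their ratio is $c_0c(s)$, with $c_0\in\mathbb Q^\times$ and $c:\Lambda\to\mathbb Q^\times$ a homomorphism. So $Z_w(s)\doteq Z_{w'}(r\cdot s)$, and this holds already for the integrands. Thus $Z_w$ converges over both $C$ and $r\cdot C$, and over their convex hull by Hölder's inequality. With (3) this gives 1. Property 2 is clear, and 3 follows from $r\nu_{w'}=\nu_w$.

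*Case* (A). Let $\ell_1(s)-1$ and $\ell_2(s)-1$ be the orders of $\sigma_wf^w_s$ along the two sections. These sections are rational by Lemma 1. Counting degrees on a fibre gives $\ell_1+\ell_2=1+\lambda_\delta$.

On the fibre over an $F$-point $y$, choose equations $x_1,x_2$ of the two sections, with determinant $1$. The integrand there is

$$e_y(s)\,\|x_1\|^{\ell_1(s)-1}\|x_2\|^{\ell_2(s)-1},$$

where $e_y$ is the exponential of a real affine function. The section $f^w_\delta$ is a vertical vector field invariant under a torus. So it is a constant multiple of the Euler field, and $\|f^w_\delta\|=|c|\,\|x_1\|\,\|x_2\|$ with $c\in\mathbb Q^\times$ independent of $y$ and $F$.

Since $r\cdot s=s-\lambda_\delta(s)\delta$, it follows that $\ell_1(r\cdot s)=1-\ell_2(s)$ and $\ell_2(r\cdot s)=1-\ell_1(s)$. By Lemma 3, the entire function $R_y=e_yR(\ell_1,\ell_2)$ satisfies

$$R_y(r\cdot s)=|c|^{-\lambda_\delta(s)}R_y(s). \tag{4}$$

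The $\ell_i$ are nonconstant, and positive on $C$ because $Z_w$ converges there. So they lie in $\mathcal A^+$. Take

$$n_\gamma=n_\gamma'=d_w+[\ell_1]+[\ell_2]-[1+\lambda_\delta].$$

Then $Z_F/\zeta^{n_\gamma}=V_F^{-1}\int R_y$ on the tube over $C$.

For $a\in C$ we have $|R_y(a+it)|\le c_1e^{c_2|t|}R_y(a)$, with constants independent of $y$. By (4), a bound of the same kind holds over $r\cdot C$. For $a\in C$ and $b\in r\cdot C$, apply the maximum principle to $e^{z^2}R_y(a+z(b-a)+it)$ on the strip $0\le\operatorname{Re}z\le1$. It bounds $|R_y|$ over the segment $[a,b]$, locally uniformly, by a multiple of $R_y(a)+R_y(r\cdot b)$. This is integrable in $y$, so 1 follows.

Property 2 holds since $\ell_1+\ell_2=1+\lambda_\delta$. Property 3 holds since $r$ fixes $\nu_w-[1+\lambda_\delta]$ and sends $[\ell_1]+[\ell_2]$ to $[1-\ell_2]+[1-\ell_1]$. □

## 4. The product formula

Call $\ell$ *antidominant* if $\bar\ell(\gamma)\le0$ for all $\gamma\in\Sigma$. Each $W_X$-orbit in $\mathcal A$ has exactly one antidominant element.

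LEMMA 4. *There is a unique $m\in\mathbb Z[\mathcal A]$ which vanishes at antidominant elements and satisfies*

$$m-r_\gamma m=n_\gamma-r_\gamma n'_\gamma\qquad(\gamma\in\Sigma). \tag{5}$$

*It is supported on $\mathcal A^+$, and $\bar m$ is $W_X$-invariant.*

*Proof.* We first show that the right sides of (5) extend to a cocycle on $W_X$. Take a word in the $r_\gamma$ which represents $1$, and let $c$ be the element which the cocycle rule assigns to it. The coboundary of $\nu$ vanishes on this word, so $c\in\mathcal G$ by property 3. Thus $c(\ell)=-c(1-\ell)$.

By property 1, $\zeta^c=1$ for $F=\mathbb Q_p$ with $p$ large. The functions $1-p^{-\ell}$, with $\ell$ taken up to sign, are multiplicatively independent modulo monomials. (Among proportional $\ell$, the largest has zeros which the others lack.) Thus $c(\ell)=-c(-\ell)$. The two relations give $c(\ell+1)=c(\ell)$, so $c=0$.

The first cohomology of a finite group with coefficients in a permutation module over $\mathbb Z$ vanishes. So (5) has a solution, unique up to invariants. The normalization determines it.

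Fix $v\in C^\circ$. Then $\langle v,\gamma^\vee\rangle>0$ for all $\gamma\in\Sigma$, by (a) and (c). Let $\ell$ minimize $\bar\ell(v)$ on the support of $m$, and suppose that $\bar\ell(v)\le0$. There is $\gamma$ with $\bar\ell(\gamma)>0$, and then $\overline{r_\gamma\ell}(v)<\bar\ell(v)$. Neither $\ell$ nor $r_\gamma\ell$ lies in $\mathcal A^+$, so (5) gives $m(r_\gamma\ell)=m(\ell)\neq0$. This contradicts minimality. The last assertion follows from property 2. □

COROLLARY. *The function $E_F=Z_F/\zeta^m$ is entire, and $E_F(u\cdot s)\doteq E_F(s)$ for $u\in W_X$.*

*Proof.* The functional equation follows from (5). Let $D\subset C^\circ$ be the convex open set on which all forms occurring in $m$, $n_\gamma$ and $n'_\gamma$ are positive. The forms occurring in $m-n_\gamma=r_\gamma(m-n'_\gamma)$ are positive on both $D$ and $r_\gamma\cdot D$. By the Proposition, $E_F$ is therefore holomorphic on the tube over the convex hull of $D\cup r_\gamma\cdot D$.

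The $W_X$-translates of $D$ and of these hulls form a connected open set. By Lemma 1(ii), this set contains $s_0\pm t\chi$ for every real $s_0$, every $\chi\in\Lambda\cap C^\circ$ and all large $t$. Its convex hull is thus $\Lambda_{\mathbb R}$. Bochner's tube theorem [7, Theorem 2.5.10] completes the proof. □

*Proof of Theorem I for large $p$.* Let $v_p$ be the measure of the set of $k\in G(\mathbb Z_p)$ whose reduction lies in $PH$. Since $S$ is connected, counting points over $\mathbb F_p$ gives

$$v_p=\frac{\Delta_G\Delta_S}{\Delta_H\Delta_L}.$$

This tends to $1$ as $p\to\infty$. On this set every $f_\chi$ is a unit. Off it, $|f_\chi|\le1$ for $\chi\in C$, with strict inequality for $\chi\in C^\circ$. Hence $|Z_F-v_p|\le1-v_p$ on the tube over $C$.

Let $\chi\in\Lambda\cap C^\circ$. Then $E_F(s_0+z\chi)$ is a holomorphic function of $p^{-z}\in\mathbb C^\times$. It tends to $v_p$ as $\operatorname{Re}z\to+\infty$. By the Corollary and Lemma 1(ii), it does so also as $\operatorname{Re}z\to-\infty$. So it is constant, and $Z_F=v_p\zeta^m$.

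For large $p$, $Z_F$ has neither zeros nor poles on the tube over $C$. Suppose that some $\ell$ in the support of $m$ has $\ell(0)\le0$, and take $\ell$ largest among its multiples in the support. Then $\zeta^m$ has a zero or a pole along $\ell=2\pi i/\log p$, which meets that tube. Hence $\ell(0)>0$ throughout. Now $Z_F(0)=1$ gives the formula. Uniqueness follows from the multiplicative independence used in Lemma 4. □

The equality $\zeta^m(0)=v_p^{-1}$ holds for all large $p$. Writing $e(G)$ for the multiset of degrees of $G$, we deduce an identity of signed multisets of positive integers:

$$\sum_\ell m(\ell)[\ell(0)]=e(H)+e(L)-e(G)-e(S). \tag{6}$$

Now let $F$ be archimedean and $d=[F:\mathbb R]$. A maximal compact subgroup of $G(F)$ has dimension $k_G=\sum_i(de_i-1)$, and likewise for $H$, $L$ and $S$. So (6) gives

$$\sum_\ell m(\ell)\,\frac{d\,\ell(0)-1}{2}=-\frac\kappa2,\qquad \kappa:=k_G-k_L-k_H+k_S. \tag{7}$$

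LEMMA 5. *Let $s_0\in\Lambda_{\mathbb R}$, $\chi\in\Lambda\cap C^\circ$ and $M_\chi=\max\|f_\chi\|$. There is $A>0$ such that*

$$Z_F(s_0+z\chi)=M_\chi^{\,z}\,z^{-\kappa/2}(A+o(1))$$

*as $|z|\to\infty$, uniformly in the closed half-plane $\operatorname{Re}z\ge0$.*

We postpone the proof to the end of this section.

*Proof of Theorem I for $F=\mathbb R,\mathbb C$.* Put $g(z)=E_F(s_0+z\chi)$. By Lemma 5, Stirling's formula and (7),

$$g(z)=e^{cz}\,z^{-\frac d2\bar m(s_0+z\chi)}(A_1+o(1))\qquad(\operatorname{Re}z\ge0).$$

Here $A_1\ne0$, and $c$ is real and depends only on $\chi$.

Choose $u$ with $\chi'=-u\chi\in C^\circ$. Then $g(z)\doteq E_F(u\cdot s_0-z\chi')$. Since $\bar m$ is invariant, the same estimate gives

$$g(z)=e^{c'z}(-z)^{-\frac d2\bar m(s_0+z\chi)}(A_2+o(1))\qquad(\operatorname{Re}z\le0),$$

with $c'$ real and $A_2\neq0$.

Both formulas hold for $z=iy$ as $y\to+\infty$. Up to powers of $y$, their absolute values are $e^{\pm\pi d\,\bar m(\chi)y/4}$. Hence $\bar m(\chi)=0$. As $\chi$ was arbitrary, $\bar m=0$. Comparing the two formulas again shows that $e^{i(c-c')y}$ has a limit, so $c=c'$.

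The entire function $e^{-cz}g(z)$ is therefore bounded, and thus constant. So $E_F(s_0+z\chi)=e^{c(\chi)z}E_F(s_0)$ for all $s_0$ and for a spanning set of $\chi$. It follows that $E_F(s)=E_F(0)e^{\langle s,y_F\rangle}$. Finally, $Z_F(0)=1$ determines $E_F(0)$. □

*Proof of Theorem II.* Here $\Lambda=X^*(T)$, $L=T$ and $S=1$. We use the variable $\lambda=\rho+s$. Put

$$v_\lambda(bkg_F)=|b|^{\lambda+\rho},\qquad J(\lambda)=\int_{H(F)}v_\lambda\,|\omega|,$$

where $\omega$ is for now any rational invariant volume form. On $H=Y_0$ we have $v_\lambda=\|f_{\lambda+\rho}\|$, and $f_{2\rho}\,\omega$ is a rational multiple of $\sigma_1$. Hence

$$J(\lambda)=J(\rho)Z_F(\lambda-\rho),\qquad J(\rho)=|j|\,\Delta_T/\Delta_G,$$

with $j\in\mathbb Q^\times$ independent of $F$. The second equality is the Gindikin–Karpelevich formula [6].

Write Harish-Chandra's integral for $\varphi_\lambda$ on the open orbit:

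$$\varphi_\lambda(h)=J(\rho)^{-1}\int_{H(F)}v_\lambda(h'h)\,v_{-\lambda}(h')\,|\omega|(h').$$

Integration over $h$ gives

$$\int_{H(F)}\varphi_\lambda\,|\omega|=\frac{J(\lambda)J(-\lambda)}{J(\rho)}. \tag{8}$$

This holds for real $\lambda$ by positivity, and in general whenever both integrals on the right converge absolutely.

In particular, $J(0)<\infty$ over $\mathbb R$. By (2), no simple root has type U for $Y_0$. Types G and N are excluded because $\alpha\in\Lambda$. So every simple root $\alpha$ has type T. Then $W_X=W$, and case (A) applies with $w=1$.

The form $\omega$ is invariant under the torus acting on a fibre of $\pi_\alpha$, so it has simple poles along both sections. Thus $\ell_i(-2\rho)=0$, while $\ell_i(0)=1$. Therefore $\ell_i=\frac12+\langle\lambda,\beta_i\rangle$, where the coweights $\beta_i$ satisfy $\beta_1+\beta_2=\alpha^\vee$ and $s_\alpha\beta_1=-\beta_2$. Equation (5) becomes

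$$(m+\nu)-s_\alpha(m+\nu)=[\ell_1]+[\ell_2]-[1-\ell_1]-[1-\ell_2].$$

Starting from the antidominant elements, where $m+\nu$ vanishes, we find

$$m+\nu=\sum_{\theta\in\Theta^+}\bigl[\tfrac12+\langle\lambda,\theta\rangle\bigr]$$

for a multiset $\Theta^+$. The same equation shows that $\Theta=\Theta^+\sqcup(-\Theta^+)$ is $W$-invariant.

By Theorem I, $J$ is holomorphic on the convex region where $\operatorname{Re}\langle\lambda,\theta\rangle>-\frac12$ for all $\theta\in\Theta^+$. This region contains $\rho$. By Landau's lemma on Laplace transforms of positive measures, $J$ converges absolutely throughout it. So (8) holds in the stated range.

It remains to find the constant. Regard $E_F$ as a function of $\lambda$. It is a constant times an exponential, so $E_F(\lambda)E_F(-\lambda)=E_F(\rho)E_F(-\rho)$. Applying (4) along a reduced word for the longest element gives $E_F(-\rho)=|c|E_F(\rho)$, with $c\in\mathbb Q^\times$ independent of $F$. By (6), $E_F(\rho)=\Delta_G/(\Delta_H\Delta_T)$. Hence (8) equals

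$$|jc|\,\frac{\Delta_G}{\Delta_H^2}\cdot\frac{\prod_{\theta\in\Theta}\zeta_F(\frac12+\langle\lambda,\theta\rangle)}{L_F(1,\lambda,\mathrm{Ad})}.$$

Replacing $\omega$ by $\omega/(jc)$ finishes the proof. □

*Proof of Lemma 5.* The integrand of (1) descends to the compact manifold $(P\backslash G)(F)$, which has dimension $k_G-k_L$. The function $\|f_\chi\|$ is nonzero exactly on $(S\backslash H)(F)$. This set is a single $H(F)$-orbit, because $B\cap H$ is connected, solvable and split.

*Step* 1. We find the critical points of $\psi=-\log\|f_\chi\|$ on this orbit. Let $H(F)=\exp(\mathfrak q)K_H$ be the Cartan decomposition induced from $g_F^{-1}K_Fg_F$. Let $e$ be a highest weight vector of weight $\chi$. Give its representation an inner product which is invariant under this compact group and for which $\mathfrak q$ acts by self-adjoint operators. Then

$$\psi(Ph)=d\cdot\log\|h^{-1}e\|+\text{const}.$$

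For $\xi\in\mathfrak q$, the function $\log\|\exp(-t\xi)h^{-1}e\|$ is convex in $t$. Its second derivative is positive unless $h^{-1}e$ is an eigenvector of $\xi$, and in that case $\exp(t\xi)$ fixes the point $Ph$. Hence the critical set of $\psi$ is a single $K_H$-orbit. It consists of minima, and the Hessian is positive definite transversally to it.

As $\psi$ is proper, this closed manifold is a deformation retract of $S(F)\backslash H(F)$. That space is homotopy equivalent to the quotient of the maximal compact subgroups. So the critical manifold has dimension $k_H-k_S$ and codimension $\kappa$.

*Step* 2. Take an embedded resolution of the complement of $S\backslash H$ in $P\backslash G$, and a fine partition of unity on its $F$-points.

Near the critical manifold, the Morse–Bott lemma reduces the integral to

$$M_\chi^{\,z}\int_{\mathbb R^\kappa}e^{-z|y|^2}\phi(y)\,dy,$$

with $\phi$ smooth and compactly supported, and $\phi(0)>0$. This gives the stated main term, uniformly for $\operatorname{Re}z\ge0$. Near any other point of the open orbit, integration by parts gives $O(M_\chi^{\operatorname{Re}z}|z|^{-N})$ for every $N$.

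Near a boundary point, $\|f_\chi\|=\prod_{i\le k}|x_i|^{a_i}$ times a positive smooth function. Here $k\ge1$, the $x_i$ with $i\le k$ are equations of the boundary components, and all $a_i>0$. Absorb the smooth factor into $x_1$ by a smooth change of coordinates. The local integral becomes

$$\int\prod_{i\le k}|x_i|^{a_iz+b_i}\,\phi(x)\,dx.$$

Integrate by parts repeatedly in $x_1,\dots,x_k$, using $\partial_i^2$ if $F=\mathbb R$ and $\partial_i\bar\partial_i$ if $F=\mathbb C$. Each step raises an exponent and gains a factor $O(|z|^{-2})$. This provides the meromorphic continuation, and bounds it by $O(M_\chi^{\operatorname{Re}z}|z|^{-N})$ for every $N$. □

## 5. Examples

1) Let $X=SL_3/SL_2$ and $s=s_1\varpi_1+s_2\varpi_2$. The only spherical root is $\alpha_1+\alpha_2$. Case (A) holds with $w=s_{\alpha_1}$, $\ell_1=2+s_1$ and $\ell_2=1+s_2$. So

$$m=[1+s_1]+[1+s_2]-[3+s_1+s_2].$$

Over $\mathbb R$, Theorem I is here Dirichlet's integral of $|x_1|^{s_1}|x_2|^{s_2}$ over the two-sphere.

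2) Let $G=SO_{n+1}\times SO_n$ be split, with $n\ge2$, and let $H=SO_n$ be embedded diagonally. The hypotheses of Theorem II hold ([8], [11]). For large $p$, the unramified integral of Ichino and Ikeda [8] is $\Delta_{SO_{n+1}}$ times the central tensor product $L$-factor, divided by the two adjoint $L$-factors at $1$. Comparison with Theorem II shows that $\Theta$ consists of the weights $\pm\lambda_i\pm\mu_j$. Therefore, for $F=\mathbb R$ or $\mathbb C$,

$$\int_{SO_n(F)}\varphi_\lambda(h)\varphi_\mu(h)\,dh=\Delta_{SO_{n+1}}\,\frac{\prod_{i,j,\pm,\pm}\zeta_F(\frac12\pm\lambda_i\pm\mu_j)}{L_F(1,\lambda,\mathrm{Ad})\,L_F(1,\mu,\mathrm{Ad})}. \tag{9}$$

So the normalized local factor of the Ichino–Ikeda conjecture equals $1$ on spherical vectors at split real places and at complex places, for the measure $dh$ of Theorem II.

3) Wan and Zhang [20] treat the pairs

$$(GL_4\times GL_2,\ GL_2\times GL_2)\qquad\text{and}\qquad(GSp_6\times GSp_4,\ G(Sp_4\times Sp_2))$$

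at finite places. Modulo the central torus contained in $H$, these pairs satisfy the hypotheses of Theorem II. The same comparison evaluates their real and complex integrals. The multiset $\Theta$ consists of the weights of $(\wedge^2\otimes\mathrm{std}_2)\oplus\mathrm{std}_4\oplus\mathrm{std}_4^\vee$ in the first case, and of $\mathrm{Spin}_7\otimes\mathrm{Spin}_5$ in the second.

## 6. Restriction of spherical functions

Formula (9) is the spherical transform of $\varphi_\lambda|_{SO_n(F)}$. For imaginary $\lambda$ this restriction lies in the Harish-Chandra Schwartz space. Indeed, $\mathfrak{so}_{n+1}=\mathfrak{so}_n\oplus F^n$, so the standard bounds for $\varphi_\lambda$ and its derivatives decay exponentially faster than the function $\varphi_0$ of $SO_n(F)$.

By [6], the spherical Plancherel density of $SO_n(F)$ is proportional to

$$\prod_\alpha\frac{\zeta_F(1+\langle\mu,\alpha^\vee\rangle)}{\zeta_F(\langle\mu,\alpha^\vee\rangle)},$$

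the product being over all roots of $SO_n$. Its numerator cancels $L_F(1,\mu,\mathrm{Ad})$ up to a constant. Harish-Chandra's inversion formula now gives a Mellin–Barnes recursion in $n$.

THEOREM. *Let $F=\mathbb R$ or $\mathbb C$. There is a constant $c_{n,F}>0$ such that, for imaginary $\lambda$ and $h\in SO_n(F)$, the spherical function of the split group $SO_{n+1}(F)$ satisfies*

$$\varphi_\lambda(h)=\frac{c_{n,F}}{L_F(1,\lambda,\mathrm{Ad})}\int_{\operatorname{Re}\mu=0}\frac{\prod_{i,j,\pm,\pm}\zeta_F(\frac12\pm\lambda_i\pm\mu_j)}{\prod_\alpha\zeta_F(\langle\mu,\alpha^\vee\rangle)}\,\varphi_\mu(h)\,|d\mu|.$$
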